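\documentclass{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{con}[thm]{Construction}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\S{{\mathcal S}}
\def\G{{\mathcal G}}
\def\L{{\mathcal L}}
\def\kk{{\mathbf k}}
\def\bb{{\mathfrak b}}
\def\sky{{\mathfrak S}}
\def\tb{\operatorname{tb}}
\def\lk{\operatorname{lk}}

\begin{document}
\title{The Jones polynomial does not detect causality in globally hyperbolic space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{causality, sky, globally hyperbolic space-time, Jones polynomial, Legendrian knot, Brunnian braid}

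\begin{abstract}
Two events in a $(2+1)$-dimensional globally hyperbolic space-time with Cauchy surface $\R^2$ are causally related exactly when their skies are linked, and Khovanov homology detects this linking. Allen and Swenberg conjectured that the Jones polynomial detects it too.

We disprove the conjecture. We construct a space-time and two chronologically related events whose skies have the Jones polynomial, and even the Kauffman bracket skein class, of the trivial link. The main step is a Legendrian tangle that undoes a stabilization at the level of the Kauffman bracket. The same tangle gives a knot that has Jones polynomial $1$ and is not smoothly slice.
\end{abstract}
\maketitle

\section{Preliminaries}\label{prelim}

All manifolds and maps are smooth. Let $\Sigma$ be a connected oriented surface, and let $\bar g_t$ be a family of Riemannian metrics on $\Sigma$ that are uniformly equivalent to a complete one. The space-time $(\Sigma\times\R,\bar g_t\oplus-dt^2)$ is globally hyperbolic, and any slice $\Sigma\times t$ identifies its space of light rays with the contact manifold $ST^*\Sigma$.

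\begin{defin}
The {\em sky} $\sky_x\subset ST^*\Sigma$ of an event $x$ is the Legendrian circle of light rays through $x$. The {\em trivial link} consists of two fibers of $ST^*\Sigma\to\Sigma$. For $\Sigma=\R^2$ we regard $ST^*\Sigma$ as the complement of an unknot $\mu\subset S^3$, and the {\em Jones polynomial} of a pair of disjoint skies is that of $\sky_x\cup\sky_y\cup\mu$. The trivial link then corresponds to the connected sum of two Hopf links.
\end{defin}

Tangles are framed and unoriented, unless stated otherwise. The Kauffman bracket $\langle T\rangle$ of a tangle is a $\Z[A^{\pm1}]$-linear combination of {\em planar diagrams}, i.e.\ of crossingless matchings of its ends, such as $(14)(23)$. We put
\[
s=-A^{-4},\qquad \theta=s^2,\qquad \delta=-A^2-A^{-2}=-A^2(1-s),\qquad R=\Z[s^{\pm1}].
\]
Thus $-s$ is the variable of the Jones polynomial. We use the standard {\em parity rule}: the coefficient of a planar diagram in $\langle T\rangle$ lies in $A^jR$ for some $j$, and $j$ changes by $2$ modulo $4$ when the diagram is changed by a saddle move.

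\begin{defin}[band tangles]
Consider a tangle $X$ with no closed components, two {\em base} ends and two {\em tip} ends. It is a {\em band tangle} if joining the tip ends by a cap turns it into the trivial framed arc. Write
\[
\langle X\rangle=z(X)\,1+g(X)\,e,
\]
where $1$ consists of two parallel strands and $e$ consists of a cup and a cap.
\end{defin}

Capping the tip gives $z(X)+\delta g(X)=1$. Hence $z(X)\in R$, $g(X)\in A^2R$, and
\begin{equation}\label{bandbracket}
\langle X\rangle=z(X)\,(1-e/\delta)+e/\delta .
\end{equation}
Band tangles can be composed, and $z$ is multiplicative. The left-handed half twist $\sigma$ has $z(\sigma)=s$ and $g(\sigma)=-A^{-2}$.

At $s=-1$ the value of $z(X)$ is $-1$ if $X$ interchanges the two strands and $1$ otherwise. With the strands directed oppositely, $X$ has writhe zero. So if $z(X)=1$, then inserting $X$ into two oppositely directed strands of a link changes neither its skein class nor its Jones polynomial.

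\begin{defin}
A {\em Legendrian band tangle} is a front, with two horizontal strands entering on the left and leaving on the right, that represents a band tangle and whose closure by two cusps has $\tb=-1$. Put $\S\subset R$ to be the set of the values $z(X)$ of Legendrian band tangles.
\end{defin}

The set $\S$ is closed under multiplication. It contains $s$, since $\sigma$ has the usual front with one crossing and two cusps. The {\em double} of a Legendrian arc, i.e.\ the arc together with its vertical push-off, is a Legendrian band tangle. Stabilizing the arc adds $\sigma^2$ to the double.

\section{Introduction and Results}\label{intro}

Low \cite{Low} proposed to read the causal relation between two events from the linking of their skies, and Penrose asked whether knot theory can be used for this purpose. Chernov and Rudyak \cite{CR} built an affine linking number that detects causality under a curvature assumption. Nat\'ario and Tod \cite{NT} showed that the bracket polynomial detects it for a large family of skies with linking number zero. Chernov and Nemirovski \cite{CN} proved the Low conjecture: if $\Sigma$ is not a sphere or a projective plane, then two events are causally related if and only if their skies intersect or form a nontrivial link.

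It remained to find out which link invariants see this. Chernov, Martin and Petkova \cite{CMP} proved that Khovanov homology does. Allen and Swenberg \cite[Conjecture 1.1]{AS} conjectured that its Euler characteristic, the Jones polynomial, is already enough. They also found links that resemble pairs of skies and are not detected by the Conway polynomial. The recent paper \cite{CHK} discusses the conjecture and notes that these links are not known to occur in any space-time.

{\bf We show that the Allen--Swenberg conjecture is false.}

\begin{thm}[see Theorem \ref{skies}]\label{main}
For every connected oriented surface $\Sigma$ there are a globally hyperbolic space-time with Cauchy surface $\Sigma$ and events $x,y$ in it such that:
\begin{enumerate}
\item $y$ is in the chronological future of $x$, and the skies $\sky_x,\sky_y$ are disjoint;
\item with suitable framings, $(\sky_x,\sky_y)$ and the trivial link are equal in the Kauffman bracket skein module of $ST^*\Sigma$;
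\item for $\Sigma=\R^2$, the two links have the same Jones polynomial.
\end{enumerate}
\end{thm}

The knot-theoretic part of the proof is the following result. It says that the bracket cannot tell that a stabilization is irreversible.

\begin{thm}[see Theorem \ref{inverse}]\label{main2}
There is a Legendrian band tangle whose Kauffman bracket is that of the right-handed full twist. In other words, $\theta^{-1}\in\S$.
\end{thm}

Allen and Swenberg observed that their conjecture is related to the question of whether the Jones polynomial detects the unknot. Theorem \ref{main2} has the following consequence for that question.

\begin{cor}\label{knot}
There is a Legendrian knot in the standard $\R^3$ with $\tb=1$ and Jones polynomial $1$. It is not smoothly slice, and in particular it is nontrivial.
\end{cor}

The proof has three parts.

{\bf 1. Exact corrections.} In Sections \ref{plugs} and \ref{ideal} we show that $\S$ is invariant under adding multiples of a fixed polynomial $(s^M-1)^k$. The key is an operation on six-ended tangles under which a certain ratio of bracket coefficients behaves additively. Iterating it along a tree produces exponentially many independent summands with only linearly growing denominators. This is enough to solve a prescribed equation exactly.

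{\bf 2. Approximation.} In Section \ref{approx} we find elements of $\S$ congruent to $\theta^{-1}$ modulo any given $(s^M-1)^k$.

{\bf 3. Realization.} Not every Legendrian link consists of skies, see \cite{NT}. In Section \ref{real} we show that a local modification of a sky can be produced by a change of the metric along a light ray with sufficiently many conjugate points.

Earlier cancellations in the bracket include the nontrivial links with the Jones polynomial of an unlink found by Eliahou, Kauffman and Thistlethwaite \cite{EKT}, and Ren's counterexample to the wrapping number conjecture \cite{Ren}. We do not use these. Changing a link by a pure braid commutator is an old device, see Stanford \cite{St}. Appendix \ref{app} is in the spirit of the density theorem of Freedman, Larsen and Wang \cite{FLW}, and the gain in $\tb$ from a positive clasp is the one used by Rudolph \cite{Ru}. Our examples are very large, and we do not exhibit a diagram.

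\section{Legendrian band sums}\label{sums}

The next lemma is the one-dimensional case of Legendrian ambient surgery \cite{DR}.

\begin{lem}\label{bandsum}
Let $L$ be a Legendrian knot or tangle, let $O$ be a disjoint Legendrian unknot with $\tb=-1$, and let $\bb$ be a band from $L$ to $O$. There is $m_0$ with the following property. Take $m\ge m_0$ and a Legendrian band tangle $Z$, and insert $\sigma^mZ$ into $\bb$ with the tip toward $O$. Then the band sum has a Legendrian representative that equals $L\cup O$ away from $\bb$ and has
\[
\tb=\tb(L)+2\lk(L,O).
\]
Here $O$ is oriented compatibly with the band.
\end{lem}

\begin{proof}
Create cusps at the feet of $\bb$ by Legendrian Reidemeister moves. Approximate the core of $\bb$ by a Legendrian arc joining these cusps, and replace the cusps by the double of the arc. This is the band sum along $\bb$ with some power $\sigma^{m_0}$ inserted. Two cusps have disappeared and the double contributes nothing to $\tb$, so $\tb=\tb(L\cup O)+1$. Inserting $\sigma^{m-m_0}Z$ into a horizontal segment of the double does not change $\tb$.
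\end{proof}

\begin{rem}\label{pass}
Passing a strand once around a bundle of parallel strands is a band sum with a ring that encircles the bundle. If the bundle is horizontal in a front, the ring can be taken Legendrian with $\tb=-1$.

Suppose that a sphere meets a tangle in four points. A full twist of three of the four strands only changes the framing. Hence passing one of these strands around two others has the same effect as a full twist of those two in the opposite sense.
\end{rem}

\begin{ex}\label{clasp}
Encircle the band tangle $1$ by a ring $O$. By Remark \ref{pass} there is a band from one of the strands to $O$, attached nearer to the base than $O$, such that the band sum is $\sigma^{-2}$. Insert $\sigma^{m+2}Z$ into this band. The result is a band tangle, because after capping the tip we can pull the two strands out of $O$.

Apply \eqref{bandbracket} to the inserted tangle. The term $e/\delta$ leaves the ring $O$, and contributes $\Phi=(-A^6-A^{-6})/\delta=-(s+1+s^{-1})$ to $z$. For $m=-2$ and $Z=1$ the total is $s^{-2}$. Therefore
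\begin{equation}\label{claspformula}
z=\Phi+s^m\kappa\, z(Z),\qquad \kappa=1+s+s^2+s^3 .
\end{equation}
The ring has linking number zero with the two strands. So by Lemma \ref{bandsum} this value is in $\S$ when $Z$ is Legendrian and $m$ is large.
\end{ex}

\section{Plugs and Brunnian braids}\label{plugs}

{\it In this section $\mathfrak q\subset R$ is a prime ideal modulo which $s$ has infinite order. We let $\kk$ be the algebraic closure of the fraction field of $R/\mathfrak q$, and fix $A\in\kk$ with $-A^{-4}=s$. A Laurent polynomial in $A$ is called {\em good} if it is nonzero in $\kk$. Nothing in this section is Legendrian.}

\begin{defin}
A {\em plug} is a tangle $T$ with no closed components and with six ends $1,\dots,6$ in a row, that becomes the trivial framed arc after adding the caps $(23)$ and $(45)$. Its {\em ports} are the pairs $U=(12)$, $G=(34)$, $F=(56)$. The only planar diagrams containing neither the arc $G$ nor the arc $F$ are
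\[
v_1=(16)(23)(45)\quad\text{and}\quad v_0=(12)(36)(45).
\]
Let $\alpha(T)$ and $\beta(T)$ be their respective coefficients in $\langle T\rangle$. When $\alpha(T)\neq0$, put $\lambda(T)=\beta(T)/\alpha(T)$. By the parity rule $\lambda(T)\in A^2\Q(s)$.
\end{defin}

We also draw band tangles with their four ends in a row and the tip in the middle, so that $1=(12)(34)$ and $e=(14)(23)$.

\begin{ex}\label{leaves}
A cup placed to the left of a band tangle $X$ is a plug with $\alpha=0$ and $\beta=g(X)$.

Next, start with $(12)(34)(56)$ and attach $X$ to the ends $2,3$ and $\sigma$ to the ends $4,5$, with the tips up. We get a plug $T_X$ with
\[
\alpha(T_X)=g(\sigma)g(X),\qquad \lambda(T_X)=1/g(X)-\delta .
\]
\end{ex}

\begin{defin}
Choose some strands of a diagram, and divide them into single strands and {\em bands}, i.e.\ adjacent pairs. A {\em Brunnian braid} for these bands is a pure braid on the chosen strands, in which the strands of each band run parallel, that becomes trivial when any one band is deleted. The strands that were not chosen are {\em idle} and pass behind.
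\end{defin}

A cap on top of a band, or a cup under it, slides through a Brunnian braid and makes it trivial. We say that it {\em kills} the braid. The following fact is proved in Appendix \ref{app}.

\begin{prop}\label{nonzero}
Divide an even number of strands into at least seven groups, each a single strand or a band, with at least one band. Let $W$ be the $\kk$-span of the planar diagrams with these ends, and let $\Pi$ be the product of the projectors $1-e/\delta$ on the bands. If $u\in W$ and $\varphi\in W^*$ satisfy $\Pi u\ne0$ and $\varphi\Pi\ne0$, then $\varphi((B-1)u)\ne0$ for some Brunnian braid $B$.
\end{prop}

A planar diagram $u$ with no arc inside a band has $\Pi u\neq0$, since $\Pi u-u$ is a combination of diagrams with such arcs. The same holds for diagrams made of caps.

\begin{con}[the gate]\label{gate}
Take $22$ strands rising from the cups $(1,2),(3,4),\dots,(21,22)$, and name the pairs
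\[
\begin{gathered}
P=(2,3),\qquad C=(4,5),\qquad Q=(20,21),\\
U_1,G_1,F_1=(8,9),(10,11),(12,13),\qquad U_2,G_2,F_2=(14,15),(16,17),(18,19).
\end{gathered}
\]
Going upward, insert three braids.
\begin{itemize}
\item $B_1$ is Brunnian for $G_1,F_1,G_2,F_2,Q,U_2$. The strands $1,2,4,5,6,7$ and $U_1$ are idle.
\item $B_2$ is Brunnian for $G_1,F_1,G_2,F_2,Q,U_1$. The strands $1,2,4,5,6,7$ and $U_2$ are idle.
\item $B_3$ is Brunnian for $P,C,U_1,G_1,F_1,U_2,G_2,F_2$. No strand is idle.
\end{itemize}
On top, close the strands $4$--$7$ by a band tangle $Y$, and the strands $8$--$13$ and $14$--$19$ by plugs $T_1$ and $T_2$, all three turned upside down. This gives a tangle $T$ with the six ends $1,2,3,20,21,22$.

The tangle $T$ is a plug. Indeed, the cap on $P$ kills $B_3$, and then the cap on $Q$ kills $B_2$ and $B_1$. After this $Y,T_1,T_2$ are closed from below exactly as in their definitions, so they disappear.
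\end{con}

\begin{prop}\label{gateformula}
Write $\alpha_i,\beta_i$ for the coefficients of $T_i$. There are $a,b_0,b_0',b_1,b_2\in\Z[A^{\pm1}]$, depending only on the braids, such that
\begin{align*}
\alpha(T)&=a\,g(Y)\,\alpha_1\alpha_2,\\
\beta(T)&=b_1\beta_1\alpha_2+b_2\alpha_1\beta_2+\bigl(b_0+b_0'g(Y)\bigr)\alpha_1\alpha_2 .
\end{align*}
The braids can be chosen so that $a,b_1,b_2$ are good.
\end{prop}

\begin{proof}
Expand $T_1$ and $T_2$ in planar diagrams. A cap on some $G_i$ or $F_i$ kills all three braids, and so do caps on both $U_1$ and $U_2$. The result then contains the cup $(21,22)$ and contributes to neither $\alpha$ nor $\beta$. Only the pairs $(v_0,v_1)$, $(v_1,v_0)$ and $(v_1,v_1)$ remain.

Whenever $B_3$ is trivial, $Y$ disappears and the cup $(1,2)$ survives, so there is no contribution to $\alpha$. For $(v_0,v_1)$ the cap on $U_1$ kills $B_3$ and $B_2$. This gives the term with $b_1$, which depends only on $B_1$. Similarly $(v_1,v_0)$ gives the term with $b_2$.

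For $(v_1,v_1)$ write $B_3=1+(B_3-1)$. The first summand gives $b_0$. In the second, the term $1$ of $\langle Y\rangle$ has a cap on $C$ and contributes zero. So the second summand is $g(Y)$ times a constant, which gives $a$ and $b_0'$.

Now we choose the braids. After the idle strands are removed, $b_1=\varphi((B_1-1)u)$. Here $u$ is a row of cups, none of them inside a band, and $\varphi$ is $\beta$ composed with the caps of $v_0$ and $v_1$. None of the remaining caps lies on a band. Also $\beta$ takes the value $-1/\delta$ on the diagram $(12)(34)(56)$ with the projector applied to its ends $4,5$. So $\varphi\Pi\ne0$, and Proposition \ref{nonzero} makes $b_1$ good. The same argument applies to $b_2$.

Finally $a=\varphi((B_3-1)B_2B_1u)$, where $u$ is the initial row of cups and $\varphi$ is $\alpha$ composed with the caps of $e,v_1,v_1$. We have $\varphi\Pi\neq0$, because $\alpha$ takes the value $-1/\delta$ on $v_0$ with the projector applied to its ends $2,3$. The projectors on the bands other than $P$ commute with $B_1$ and $B_2$. So they send $B_2B_1u$ to a nonzero vector, which is the cup $(1,2)$ times a vector $w$. Applying the projector on $P$ and then the cap $(1,2)$ gives $(\delta-\delta^{-1})w\ne0$. Hence Proposition \ref{nonzero} applies again.
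\end{proof}

\begin{con}[the corrector]\label{corrector}
Take $18$ strands rising from the cups
\[
(1,18),\ (2,3),\ (4,5),\ (6,7),\ (8,9),\ (10,11),\ (12,13),\ (14,17),\ (15,16).
\]
Name the pairs $D=(1,2)$, $C=(3,4)$, $U=(7,8)$, $G=(9,10)$, $F=(11,12)$, $Q=(13,14)$ and $E=(17,18)$. Going upward, insert:
\begin{itemize}
\item a band tangle $X$ on $D$, with the tip down;
\item a braid $B_4$, Brunnian for $D,C,G,F,Q,E$, with $U$ idle;
\item a braid $B_5$, Brunnian for $C,U,G,F,Q,E$, with no idle strands;
\item a band tangle $\sigma^mZ$ on $Q$, with the tip up.
\end{itemize}
On top, close the strands $3$--$6$ by a band tangle $Y$ and the strands $7$--$12$ by a plug $T$, both upside down. Add the caps $(14,15)$ and $(13,16)$. Call the result $X'$, with base $D$ and tip $E$.

If the braids are trivial then $X'=X$. A cap on $E$ kills both braids, so $X'$ is a band tangle. Cutting $Q$ also kills both braids, and leaves $X$ together with a split unknot. Thus {\em $X'$ is a band sum of $X$ and a split unknot, along a band that depends only on $T$ and $Y$, with $\sigma^mZ$ inserted into the band.}
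\end{con}

\begin{prop}\label{correctorformula}
There are $p_0,p_1,p_2\in\Z[A^{\pm1}]$, depending only on the braids, such that
\begin{equation}\label{corr}
z(X')=z(X)+s^mz(Z)g(Y)\Bigl[z(X)\bigl(p_0\alpha(T)+p_1\beta(T)\bigr)+g(X)\,p_2\,\alpha(T)\Bigr].
\end{equation}
The braids can be chosen so that $p_1$ and $p_2$ are good.
\end{prop}

\begin{proof}
Write $B_5B_4=1+(B_5B_4-1)$. The first summand gives $z(X)$. The second is annihilated by a cap on $Q$, so by \eqref{bandbracket} the tangle $\sigma^mZ$ multiplies it by $s^mz(Z)$.

Expand $X$, $Y$ and $T$ in the second summand. Caps on $C$, $G$ or $F$ kill both braids, so only the term $e$ of $Y$ and the terms $v_0,v_1$ of $T$ matter. The term $v_0$ kills $B_5$, and the term $e$ of $X$ kills $B_4$, so together they give zero. The pairs $(1,v_1)$, $(1,v_0)$ and $(e,v_1)$ give $p_0$, $p_1$ and $p_2$.

The constants $p_1$ and $p_2$ have the forms $\varphi((B_4-1)u)$ and $\varphi((B_5-1)u)$. In each case no cup of $u$ and no cap on top lies inside a band of the braid in question. The coefficient of $1$ on the four remaining ends is unchanged by the projectors on $D$ and $E$. So Proposition \ref{nonzero} applies.
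\end{proof}

\section{Adding multiples of a fixed polynomial}\label{ideal}

{\it Until Theorem \ref{idealthm} we keep $\mathfrak q$, and fix braids as in Propositions \ref{gateformula} and \ref{correctorformula}.}

Let $\G$ be the set of the good values $g(X)$ of band tangles, and put $g_0=A^{-4}p_1/\delta$.

\begin{lem}\label{supply}
\begin{enumerate}
\item $\pm s^mg_0\in\G$ for all $m\in\Z$.
\item If $g,g'\in\G$, then $-A^{-2}b_i\,gg'\in\G$ for $i=1,2$.
\item Some element of $\G$ vanishes at $s=1$. For every $\zeta$ on the unit circle, $\G$ has elements whose absolute value at $s=\zeta$ is arbitrarily small.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In \eqref{corr} take $X=Z=1$ and $Y=\sigma^{\pm1}$, and let $T$ be a cup next to $\sigma$. Note that $g(\sigma^{-1})=-s^{-1}g(\sigma)$.

(2) Let $g=g(X)$ and $g'=g(X')$. In the gate take $Y=1$, let $T_i$ be a cup next to $X$, and let the other plug be $T_{X'}$. Then $B_3$ is killed, so the result is a cup next to a band tangle. Its coefficient $\beta$ is $b_i\,g\,g(\sigma)g'$.

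(3) For $\zeta\ne1$ use $g(\sigma^n)=(1-s^n)/\delta$ with $\zeta^n$ close to $1$. By Example \ref{clasp} there is a band tangle with $z=s^{-4m-6}(\Phi+s^m\kappa)$. Here $1-z$ is divisible by $(s-1)^2$, so $g$ vanishes at $s=1$. The equation $z=1$ in $\kk$ has degree four in $s^m$, so $g$ is good for all but at most four $m$.
\end{proof}

Let $\|f\|$ denote the sum of the absolute values of the coefficients of a Laurent polynomial $f$. For $\mathbf i=(i_1,\dots,i_r)$ put $D^{-\mathbf i}=\prod D_j^{-i_j}$ and $|\mathbf i|=\sum i_j$.

\begin{lem}\label{digits}
Let $D_1,\dots,D_r\in R$ be nonzero. Suppose that there are $h_j\in\Q[s^{\pm1}]$ with $\sum h_j=1$ and $\sum\|h_jD_j\|\le\frac12$. Then every element of $\Lambda=R[D_1^{-1},\dots,D_r^{-1}]$ can be written, for some $n\geq1$, as
\[
\sum_{|\mathbf i|=n}f_{\mathbf i}D^{-\mathbf i},\qquad i_j\ge0,\quad f_{\mathbf i}\in R,\quad \|f_{\mathbf i}\|\le2^{n-1}.
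\]
\end{lem}

\begin{proof}
Without the bound this is clear. Let $N$ be a common denominator of the coefficients of the $h_j$. Dividing coefficients with remainder, write $f\in R$ as $Nf'+f''$. Here $\|Nf'\|\le\|f\|$, and $f''$ has coefficients of absolute value less than $N$ and involves only monomials of $f$. Then
\[
f=\sum_j\frac{Nf'h_jD_j}{D_j}+\frac{f''D_1}{D_1}.
\]
The numerators lie in $R$. Their norms add up to at most $\frac12\|f\|$ plus a constant times the number of monomials of $f$.

Apply this to all the $f_{\mathbf i}$, which raises $n$ by one, and repeat. There are $O(n^{r-1})$ indices $\mathbf i$, and all exponents of $s$ are $O(n)$. So $S_n=\sum\|f_{\mathbf i}\|$ satisfies $S_{n+1}\le\frac12S_n+O(n^r)$. Hence $S_n=O(n^r)$.
\end{proof}

\begin{prop}\label{tuning}
There is a plug $T$ such that $\alpha(T)$ is good and $p_0\alpha(T)+p_1\beta(T)=p_2\alpha(T)/\delta$.
\end{prop}

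\begin{proof}
We need $\lambda(T)=\lambda_*$, where $\lambda_*=(p_2/\delta-p_0)/p_1$. Formula \eqref{corr} takes values in $R$ for all $X$ and all plugs $T_{X_1}$ of Example \ref{leaves}. Together with the parity rule this shows that $\lambda_*\in A^2\Q(s)$.

{\it Step 1: affine operations.} By Lemma \ref{supply} there is a good $g_*$, divisible by $(\delta b_1b_2)^2g_0$, such that $\pm g_*g\in\G$ for all $g\in\G$. By Proposition \ref{gateformula}, a gate with $g(Y)=\pm g_*g$ acts on the ratios $\lambda$ by
\[
(\lambda_1,\lambda_2)\longmapsto\pm\Bigl(\frac{\lambda_1}{d}+\frac{\lambda_2}{d'}\Bigr)+\mathrm{const},\qquad d=\frac{ag_*g}{b_1},\quad d'=\frac{ag_*g}{b_2}.
\]
It preserves goodness of $\alpha$. Both $d$ and $d'$ are Laurent polynomials, and they lie in $R$ because all ratios $\lambda$ lie in $A^2\Q(s)$. The polynomial $d$ is divisible by $b_1b_2\delta^2g_0$. Hence $1/d'$ and $1/(s-1)$ lie in $R[1/d]$, while $\lambda_*$, $1/g_0$ and the constant lie in $A^2R[1/d]$.

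By Lemma \ref{supply}(3) and compactness, we can choose $g_1,\dots,g_r\in\G$ so that the open sets $\{|d_j|<1\}$ cover the unit circle. Here $d_j$ is the polynomial $d$ for $g=g_j$.

{\it Step 2: an operation with paired inputs.} We compose gates along a tree. Start with any tree of gates with $g=g_1$ that has $r$ inputs. Into each input feed a complete tree of depth two. Two of its inputs have the same coefficient $1/(d_1d_1')$. Feed these two from gates with $g(Y)=g_*g_1$ and $g(Y)=-g_*g_1$ respectively. For each $j$ we now have two inputs with opposite coefficients $\pm1/E_j$, where $E_j\in R$.

Into each of these two inputs feed a chain of $\ell$ gates with $g=g_j$, always using the first input of a gate. Fill all unused inputs with a plug $T_X$ that has $g(X)=g_0$. We obtain an operation on $2r$ plugs that acts by
\begin{equation}\label{op}
(\lambda_j,\lambda_j')_{j=1}^r\longmapsto c+\sum_{j=1}^r\frac{\lambda_j-\lambda_j'}{D_j},\qquad D_j=E_jd_j^{\ell},\quad c\in A^2\Lambda,
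\end{equation}
with $\Lambda$ as in Lemma \ref{digits}.

Take a smooth partition of unity $\chi_j$ on the circle, subordinate to the sets $\{|d_j|<1\}$ and invariant under complex conjugation. Then $\chi_jE_jd_j^\ell\to0$ in $C^1$ as $\ell\to\infty$. The $C^1$ norm controls the sum of the absolute values of the Fourier coefficients. Fix $\ell$ large, and approximate the $\chi_j$ in $C^1$ by $h_j\in\Q[s^{\pm1}]$ with $\sum h_j=1$. The hypothesis of Lemma \ref{digits} now holds.

{\it Step 3: iteration.} Compose \eqref{op} with itself along a complete tree of depth $n$. Feed the inputs with plugs $T_X$ having $\lambda=s^m/g_0-\delta$, where $m$ is chosen separately for each input. These exist by Example \ref{leaves} and Lemma \ref{supply}(1). All the constants except the outermost $c$ cancel in pairs, so
\[
\lambda(T)=c+\frac1{g_0}\sum_{|\mathbf i|=n}V_{\mathbf i}D^{-\mathbf i}.
\]
Each $V_{\mathbf i}$ is a sum of at least $2^{n-1}$ differences $s^m-s^{m'}$, with exponents that we are free to choose. So it can be $(s-1)f_{\mathbf i}$ for any $f_{\mathbf i}\in R$ with $\|f_{\mathbf i}\|\le2^{n-1}$. Apply Lemma \ref{digits} to $g_0(\lambda_*-c)/(s-1)\in\Lambda$.
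\end{proof}

\begin{thm}\label{idealthm}
There are positive integers $M,k$ such that $\S+(s^M-1)^kR\subset\S$.
\end{thm}

\begin{proof}
Fix $\mathfrak q$ and take $T$ from Proposition \ref{tuning}. Since $z(X)+\delta g(X)=1$, the square bracket in \eqref{corr} equals $p_2\alpha(T)/\delta$ for {\em every} $X$. Put $c_{\mathfrak q}=g(\sigma)p_2\alpha(T)/\delta$. It lies in $R$ by \eqref{corr}, and it is not in $\mathfrak q$.

Take $Y=\sigma^{\pm1}$. If $X$ and $Z$ are Legendrian and $m$ is large, then $X'$ is Legendrian by Lemma \ref{bandsum}. So for some $m_0$ the set $\S$ is invariant under adding $\pm s^mz\,c_{\mathfrak q}$, for all $m\ge m_0$ and $z\in\S$.

The additive group generated by $\S$ is a ring. It contains $s$, and it contains $\Phi+s^m\kappa$ for large $m$, whose lowest term is $-s^{-1}$. So this ring is $R$, and $\S+c_{\mathfrak q}R\subset\S$.

Let $I$ be the ideal generated by all the $c_{\mathfrak q}$. Then $\S+I\subset\S$, and $s$ has finite order modulo every prime that contains $I$. There are finitely many minimal primes over $I$, so some $s^M-1$ lies in the radical of $I$.
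\end{proof}

\section{Undoing a stabilization}\label{approx}

Our aim is to show that $1\in\theta\S$. We approach $1$ by iterating polynomial maps.

\begin{defin}
A polynomial $\psi(u)$ with coefficients in $\Q(s)$ is {\em admissible} if $\psi(1)=1$ and $\psi(\theta\S)\subset\theta\S$.
\end{defin}

Products and compositions of admissible polynomials are admissible, and these operations respectively add and multiply the derivatives $\psi'(1)$. If $X$ is Legendrian and $u=\theta z(X)$, then $z(\sigma^{2N}X^N)=u^N$. For large $N$, Lemma \ref{bandsum} lets us insert this tangle into a given band.

\begin{lem}\label{generic}
Let $\zeta$ be a root of unity with $\zeta^3\ne1$. There is an admissible $\psi\in R[u]$ such that $\psi'(1)$ vanishes at $s=\zeta$.
\end{lem}

\begin{proof}
We have $\Phi+s^{-2}\kappa=\theta^{-1}$ and $\Phi+s^{-1}\kappa=\theta$. Let $u\in\theta\S$ and let $N$ be large. By \eqref{claspformula}, the set $\S$ contains
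\[
\theta^{-1}\bigl(1+\kappa(u^N-1)\bigr)\quad\text{and}\quad\theta\bigl(1+s^{-3}\kappa(u^{3N}-1)\bigr).
\]
Hence $\psi_1=1+\kappa(u^N-1)$ and $\psi_2=\bigl(1+s^{-3}\kappa(u^{3N}-1)\bigr)\psi_1^2$ are admissible. Their derivatives at $1$ are $N\kappa$ and $N\kappa(3s^{-3}+2)$.

The algebraic number $\xi=3\zeta^{-3}+2$ has no conjugate in $[0,\infty)$. By P\'olya's theorem \cite[Theorem 56]{HLP}, its minimal polynomial times a large power of $1+\xi$ has positive coefficients. So $\sum_{i=0}^dn_i\xi^i=0$ for some positive integers $n_i$. Let $\psi$ be the product over $i$ of the $n_i$-th powers of a composition of $i$ copies of $\psi_2$ and $d-i$ copies of $\psi_1$.
\end{proof}

The cube roots of unity require a different construction. Let $X$ be a band tangle. Capping both of its ends gives an unknot $K$. The trace closure of $X\sigma^j$ is obtained from $K$ by a band surgery along an arc $\mathfrak a$ that joins the two caps. The double branched cover of this closure is therefore an integral surgery on the lift of $\mathfrak a$ to $S^3$, see \cite{Mo}, and the surgery coefficients for consecutive $j$ are consecutive. So its first homology group is $\Z/(\nu+j)$ for an integer $\nu=\nu(X)$.

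\begin{lem}\label{classical}
$z(X)\equiv s^{\nu(X)}$ modulo $(s-1)^2(s^2+s+1)$.
\end{lem}

\begin{proof}
On the unit circle, the Jones polynomial of the closure of $X\sigma^j$ has absolute value $|1+(\delta^2-1)s^jz|/|\delta|$. At $s=1$ this equals $|j+z'(1)|$. It is also the determinant $|j+\nu|$, so $z'(1)=\nu$.

Let $s=\omega$ be a primitive cube root of unity, so that $\delta^2=3$. By \cite{LM} the absolute value is $(\sqrt3)^{d}$, where $d$ is the dimension of the first $\Z/3$-homology of the double branched cover. Thus $|1+2\omega^jz(\omega)|$ is $3$ when $3$ divides $\nu+j$, and is $\sqrt3$ otherwise. Summing the squares over $j=0,1,2$ gives $|z(\omega)|=1$. It follows that $z(\omega)=\omega^\nu$.
\end{proof}

\begin{con}\label{twistknot}
Take a line running from a base to a tip, make a negative kink in it, and change the crossing of the kink. We get an unknotted long knot $J_0$. It is the band sum of the line with a meridian of linking number $+1$, along a band $\gamma$ whose foot is nearer to the base than the meridian. Let $J_n$ be obtained by inserting $\sigma^{2n}$ into $\gamma$. By Lemma \ref{bandsum} we can fix $n$ so that $J_n$ is Legendrian, with $\tb$ greater by $2$ than that of the line.
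\end{con}

\begin{lem}\label{cubic}
There is an admissible $\psi_0=1+\sum_{i\ge1}c_i(u-1)^i$ such that $c_1\in(s^3-1)R$ and $c_i\in(s-1)^{1-i}R$. Moreover $\psi_0(\theta^M)\equiv1$ modulo $(s-1)^2$ for all $M\geq1$.
\end{lem}

\begin{proof}
By Remark \ref{pass}, we can turn $J_n$ into $J_0$ by passing the strand just before the foot of $\gamma$ around $\gamma$, $n$ times. Do this to the double of $J_n$, passing its two strands one after the other. This amounts to $2n$ band sums with parallel rings $O_j$, each of which encircles the four strands of the doubled $\gamma$. The bands $\bb_j$ are attached before the foot of $\gamma$. They miss $\gamma$ and the discs that span the rings. The framing of the double has not changed, so the result is $\sigma^{-4}$.

Insert band tangles $Z_j$ into the $\bb_j$, and call the result $X$. It is a band tangle: after capping the tip we can retract the double past the foot of $\gamma$, and this frees all the rings. Each ring has linking number zero with the four strands. So $X$ is Legendrian when every $Z_j$ is $\sigma^{2N}X_1^N$, with $X_1$ Legendrian and $N$ large.

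Writing \eqref{bandbracket} as $1+(z-1)(1-e/\delta)$, we get
\[
z(X)=\sum_{S\subset\{1,\dots,2n\}}y_S\prod_{j\in S}\bigl(z(Z_j)-1\bigr),\qquad y_\emptyset=\theta^{-2}.
\]
Suppose that $e$ is inserted into $l\geq1$ of the bands. Capping the tip then gives a trivial arc and $l$ trivial circles, so the coefficient of $1$ in this tangle is divisible by $\delta$. Hence $y_S\in(s-1)^{1-|S|}R$ for $S\neq\emptyset$. Define $\psi_0(u)$ to be $\theta^2z(X)$ with every $z(Z_j)$ replaced by $u^N$. It is admissible, and $c_i\in(s-1)^{1-i}R$.

We claim that $\nu(X)=-4$ whenever all the $Z_j$ are powers of $\sigma$. Retract the tip of $K$ to a point between the feet of the $\bb_j$ and the foot of $\gamma$. The arc $\mathfrak a$ now follows $J_n$. The disc spanning $O_j$, extended along $\bb_j$ up to $Z_j$, lifts to a disc $\Delta_j$ in the double cover branched over $K$. These discs are disjoint, and half twists in $Z_j$ lift to full twists along $\Delta_j$. Such a twist changes the surgery coefficient by plus or minus the square of the intersection number of $\Delta_j$ with the lift of $\mathfrak a$.

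The arc $\mathfrak a$ crosses the disc of $O_j$ twice, in opposite directions, along the two edges of $\gamma$. The subarc between these crossings closes up to a loop that bounds a disc disjoint from $K$, formed by a part of $\gamma$ and the meridian disc. So the two crossings cancel in each sheet of the cover. The intersection number is zero, and the claim follows.

By Lemma \ref{classical}, for these $Z_j$ we have $z(X)\equiv\theta^{-2}$ modulo $(s-1)^2(s^2+s+1)$. This gives the last assertion. Taking one $Z_j$ equal to $\sigma$ and the others trivial shows that $s^3-1$ divides $y_{\{j\}}$. Hence it divides $c_1=N\theta^2\sum_j y_{\{j\}}$.
\end{proof}

\begin{thm}\label{inverse}
$\theta^{-1}\in\S$.
\end{thm}

\begin{proof}
Take $M,k$ from Theorem \ref{idealthm}, and start with $u=\psi_0(\theta^M)\in\theta\S$. Then $u-1$ vanishes at every root $\zeta$ of $s^M-1$, and it vanishes to order at least $2$ at $s=1$.

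Apply to $u$ one of the polynomials $\psi$ of Lemmas \ref{generic} and \ref{cubic}. The order of vanishing of $u-1$ does not decrease at any $\zeta$, and it increases at each $\zeta$ where $\psi'(1)$ vanishes. For $\psi_0$ and $\zeta=1$, note that if this order is $l\ge2$, then a term with $i\ge2$ has order at least $il-i+1>l$.

Every $\zeta$ is covered by one of the two lemmas. So after finitely many steps we get $u\in\theta\S$ with $u-1\in(s^M-1)^kR$. By Theorem \ref{idealthm}, $\theta^{-1}=\theta^{-1}u-\theta^{-1}(u-1)\in\S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{knot}]
In Construction \ref{twistknot} insert $\sigma^{2n}Z$ into $\gamma$, where $Z$ is Legendrian and $z(Z)=\theta^{-n}$. The closed knot has $\tb=1$, and it has the Jones polynomial of the unknot $J_0$. It is not smoothly slice by the inequality $\tb\le2g_4-1$ of \cite{Ru}.
\end{proof}

\section{Realization by skies}\label{real}

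On $ST^*\R^2$ we use coordinates $(q,\vartheta)$ and the contact form $\eta=p\cdot dq$, where $p=(\cos\vartheta,\sin\vartheta)$. The contact planes are oriented by $d\eta$. Let $V$ be the line field tangent to the fibers.

The contact vector field with Hamiltonian $H$ has $\dot q=Hp+H_\vartheta p^\perp$. So its linearized flow turns $V$ counterclockwise at the rate $H+H_{\vartheta\vartheta}$. The light rays of $\bar g_t\oplus-dt^2$ follow the isotopy whose Hamiltonian is the $\bar g_t$-norm of $p$. The Euclidean metric gives $H=1$, which is the Reeb flow.

\begin{defin}
A contact isotopy $\phi_t$, $0\le t\le3$, with $\phi_0=\mathrm{id}$ is {\em optical} if its Hamiltonian satisfies $H+H_{\vartheta\vartheta}>0$ everywhere, and equals $1$ for $t\notin[1,2]$ and outside a compact set. Let $L_x$ be the image under $\phi_3$ of the fiber over $(0,0)$, and let $L_y$ be the fiber over $(3,0)$.
\end{defin}

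Put $\L_t=(\phi_3\phi_t^{-1})_*V$. The inequality says that at every point $\L_t$ turns clockwise with nonzero speed. Note that $\L_0$ is tangent to $L_x$ and $\L_3$ is tangent to $L_y$.

Suppose that $L_x$ and $L_y$ have exactly one common point $\rho$, and that their tangents at $\rho$ are distinct. Take a Darboux chart $(u,v,w)$ centered at $\rho$ in which
\[
\eta=dw+\tfrac12(u\,dv-v\,du),
\]
$L_x$ is the $u$-axis, and $L_y$ is the $v$-axis. It is obtained from any strict Darboux chart by straightening the two Lagrangian projections with an area preserving map. We measure angles in the projection to the $(u,v)$-plane.

The line $\L_t(\rho)$ turns through a total angle $(\iota+\frac12)\pi$, and we call the integer $\iota$ the {\em index}. Let $\Theta>0$ be the part of this angle that is covered during $[1,2]$. The Euclidean metric has no conjugate points, so less than $\pi$ is covered during each of $[0,1]$ and $[2,3]$. Hence $\Theta>(\iota-2)\pi$.

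\begin{lem}\label{budget}
Let $\chi_\tau$, $0\le\tau\le1$, be a compactly supported contact isotopy of the model $\R^3$. Assume that its linearization turns no line of a contact plane clockwise at a rate greater than $C$, where $0<C<\Theta$. Let $\chi^\epsilon_\tau$ be its conjugate by $(u,v,w)\mapsto(\epsilon u,\epsilon v,\epsilon^2w)$. Then for all small $\epsilon$ there is an optical isotopy $\phi'_t$ with $\phi_3'=\chi_1^\epsilon\phi_3$. Its Hamiltonian differs from that of $\phi_t$ only near the trajectory of $\rho$.
\end{lem}

\begin{proof}
Let $\varpi(t)>0$ be the angular speed of $\L_t(\rho)$, and take $C<C'<\Theta$. Choose a nondecreasing $\tau(t)$, equal to $0$ near $[0,1]$ and to $1$ near $[2,3]$, with $\tau'\le\varpi/C'$. Put
\[
\phi'_t=\phi_t\,\phi_3^{-1}\chi^\epsilon_{\tau(t)}\phi_3,\qquad\text{so that}\qquad \L'_t=\bigl(\chi_1^\epsilon(\chi^\epsilon_{\tau(t)})^{-1}\bigr)_*\L_t .
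\]
The new line field turns clockwise provided that $\L_t$, followed along an orbit of $\chi^\epsilon_{\tau(t)}$, turns clockwise relative to a line carried by the linearized isotopy.

The bound $C$ is invariant under the rescaling. The support of $\chi^\epsilon$ has size $O(\epsilon)$, and so does its velocity. The relative clockwise speed is therefore at least $\varpi-C\tau'-O(\epsilon)$, which is positive for small $\epsilon$.
\end{proof}

Suppose that $\chi_1$ takes the $u$-axis to a curve that again meets the $v$-axis in one point, with distinct tangents. Let the tangent of this curve turn counterclockwise through an angle $\Omega$ between a far end and that point. The total angle from $V$ to the tangent of $L_x$ is continuous along $L_x$, and it is unchanged outside the support. So the new index is the integer part of $\iota+\frac12+\Omega/\pi$. In particular, {\em the index does not decrease if $\Omega\ge0$.}

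To {\em insert a band tangle $X$ at the double point}, raise $L_x$ slightly in the Reeb direction $\partial_w$. Then send a thin vertical finger down from it, with the tip passing through the double point, and insert $X$ into the finger. Successive insertions compose the tangles. To {\em lower} the double point, push $L_x$ slightly in the direction $-\partial_w$ near it.

\begin{lem}\label{model}
There is a compactly supported contact isotopy of the model $\R^3$ that has $\Omega\geq0$ and whose effect on the two axes is to insert, at the double point, a band tangle with $z=\theta^{-1}$.
\end{lem}

\begin{proof}
Raise the $u$-axis near the origin by a Legendrian isotopy. Place a small Legendrian unknot $O$ with $\tb=-1$ above the $v$-axis so that it touches the axis at one point. Choose a band from the raised $u$-axis to $O$ such that the band sum is smoothly the original singular link. Apply Lemma \ref{bandsum} with $m$ even. By Theorem \ref{inverse} we can choose $Z$ with $z(\sigma^mZ)=\theta^{-1}$.

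Next we arrange that $\Omega\ge0$. Let $X_1$ be a Legendrian band tangle with $z(X_1)=\theta^{-1}$. Its closure is an unknot with $\tb=-1$, so it has rotation number zero. Hence both strands of $X_1$ turn through the same angle from base to tip. Rotating the front by $\pi$ about its horizontal axis reverses this angle and preserves $z$, so we may assume that the angle is nonnegative. Compose $X_1$ with the double of a stabilized arc that turns through $+2\pi$. We get a Legendrian band tangle with $z=1$ that turns through at least $2\pi$. Insert sufficiently many copies of it into the band.

Taken by itself, the resulting curve is a long unknot with the same $\tb$ as the $u$-axis. The Legendrian unknot with $\tb=-1$ is unique \cite{EF}, and long Legendrian knots are classified by their closures \cite{DG}. So the curve is the image of the $u$-axis under a compactly supported contact isotopy.
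\end{proof}

\begin{thm}\label{skies}
Theorem \ref{main} holds.
\end{thm}

\begin{proof}
Start with $H=1$. Then $L_x$ and $L_y$ are the skies of two events on a common light ray in Minkowski space, and they have one double point. Lowering it gives the trivial link. Let $C_0$ be a bound, as in Lemma \ref{budget}, for the isotopy of Lemma \ref{model}. Fix $n$ with $(2n-2)\pi>C_0$.

{\it Step 1: creating conjugate points.} Put $r^2=u^2+v^2$, and consider the contact Hamiltonian
\[
h=2\pi n\bigl(\sqrt{1+r^2}-1\bigr).
\]
Multiply it by a cutoff function of $r/r_1$ that equals $1$ for $r\le r_1$, and then by a slowly varying cutoff function of $w$. The flow of a function of $u,v$ turns a line counterclockwise at the rate given by the Hessian. Since $h$ is convex and grows linearly, the clockwise rate after the cutoffs is as small as we wish if $r_1$ is large. So Lemma \ref{budget} applies.

A point of the $u$-axis with $r\le r_1$ is rotated through the angle $h'/r=2\pi n/\sqrt{1+r^2}$. It is raised by
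\[
h-\tfrac12rh'=\pi n\,\frac{(\sqrt{1+r^2}-1)^2}{\sqrt{1+r^2}},
\]
which is positive for $r>0$. Points with $r\ge r_1$ are rotated by less than $\pi/2$. So the new $L_x$ is a double spiral that meets $L_y$ only at the origin and passes above it at all other crossings. Unwinding the spiral shows that we have inserted $\sigma^{2n}$ at the double point. The index is now $2n$.

Fix one of the other crossings. It gives a point of $L_x$ that is obtained from a point of $L_y$ by the Reeb flow in a time $a_0\in(0,1)$. All later modifications are made on such small scales that they do not move this point.

{\it Step 2: removing the twists.} Apply Lemma \ref{budget} to the isotopy of Lemma \ref{model}, $n$ times in succession, each time in a chart at the current double point. This is possible because the index stays at least $2n$, so that $\Theta>C_0$. The total inserted tangle now has $z=\theta^n\theta^{-n}=1$.

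Lower the double point by one more small modification. The link $(L_x,L_y)$ is then obtained from the trivial link by inserting a band tangle with $z=1$ into a finger. It therefore has the skein class and the Jones polynomial of the trivial link.

{\it Step 3: passing to a Lorentz metric.} The Hamiltonian differs from $1$ only for $t\in[1,2]$, $q$ near $(t,0)$ and $\vartheta$ near $0$. Make the same change near $\vartheta=\pi$, so that $H$ becomes $\pi$-periodic in $\vartheta$. This does not affect $L_x$, since the rays from the origin with $\vartheta$ near $\pi$ are near $(-t,0)$. Now
\[
H(\vartheta)=\frac12\int_0^\pi|\sin(\vartheta-\vartheta')|\,(H+H_{\vartheta\vartheta})(\vartheta')\,d\vartheta' .
\]
Replace $|\sin|$ by $(\sin^2+\epsilon^2\cos^2)^{1/2}$, and then replace the integral by a Riemann sum. Since $H+H_{\vartheta\vartheta}$ is smooth and positive, this approximates $H$ in $C^\infty$ by the mean of finitely many Riemannian norms that depend smoothly on $(q,t)$.

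During $[1,2]$ let $\bar g_t$ run through the corresponding metrics cyclically and rapidly, with short smooth transitions. At other times let it be Euclidean. The Hamiltonians are uniformly bounded in $C^\infty$, and their time integrals converge to those of the mean as the cycles get shorter. By averaging, the light ray flow converges in $C^1$ to the flow of the mean.

So for the events $x=((0,0),0)$ and $y=((3,0),3)$, we can make $\sky_x$ as $C^1$-close to $L_x$ as we wish in the slice $t=3$, while $\sky_y=L_y$. The link type is then unchanged. The point fixed in Step 1 gives a light ray from $x$ that, at the time $3-a_0$, is as close as we wish to the position $(3,0)$. The metric is flat for $t\geq 2$, so $y$ is in the chronological future of $x$.

Up to the time $3$, the rays from $x$ stay in a bounded disc. Make $\bar g_t$ Euclidean outside a larger disc, embed a still larger disc in $\Sigma$, and extend by a complete metric independent of $t$. This space-time is globally hyperbolic and has all the required properties.
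\end{proof}

\begin{rem}
For $\Sigma=\R^2$ the link in Theorem \ref{main} is nontrivial by \cite{CN}, and Khovanov homology detects it by \cite{CMP}. So Khovanov homology is strictly stronger than the Jones polynomial on links of skies. We do not know whether the Links--Gould polynomial detects causality, as is conjectured in \cite{CHK}.
\end{rem}

\appendix
\section{The action of Brunnian braids}\label{app}

Here we prove Proposition \ref{nonzero}. Let $c_1,\dots,c_m\in\{1,2\}$ be the sizes of the groups, where $m\ge7$. The pure braid group $P_m$ acts on $W_0=\Pi W$ by cabling. A Brunnian braid $B$ commutes with the projectors and fixes every diagram with a cup inside a band. Hence $B-1=\Pi(B-1)\Pi$, and it suffices to work in $W_0$.

Since $A$ is not a root of unity, all quantum integers are nonzero in $\kk$, and the recoupling theory of \cite{KL} applies. The space $W_0$ has a basis indexed by the sequences $0=x_0,x_1,\dots,x_m=0$ in which every triple $(x_{i-1},c_i,x_i)$ is admissible. Up to a constant factor, the full twist of a set of groups with total color $x$ has the eigenvalue $A^{x(x+2)}$.

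\begin{lem}\label{irred}
The representation $W_0$ of $P_m$ is irreducible. Two distinct standard generators of $P_m$ that share an index do not commute on $W_0$.
\end{lem}

\begin{proof}
The full twists of the first $i$ groups, $i\le m$, separate the basis vectors. So every invariant subspace is spanned by basis vectors.

Fix all the entries of a sequence except $x_i$. On the resulting block, the twist of the groups $i$ and $i+1$ has distinct eigenvalues, indexed by their total color $j$. The largest possible $j$ is $\min(c_i+c_{i+1},x_{i-1}+x_{i+1})$. For this $j$ one of the triples in the $6j$-symbol is degenerate. The formula for the symbol in \cite{KL} then has a single term, a nonzero ratio of quantum factorials. Thus all the entries of the corresponding eigenprojection are nonzero, and an invariant subspace contains either all of the block or none of it.

Raising one entry at a time, we can connect every sequence to the one with $x_i=\min(c_1+\dots+c_i,\;c_{i+1}+\dots+c_m)$. This proves irreducibility.

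For the second statement we may assume, after changing coordinates by a braid, that the two generators twist the groups $1,2$ and $2,3$. The value $x_3=c_1+c_2+c_3-2$ is at most $4$, and it occurs because at least four groups remain. It leaves two choices for $x_2$. On this block the first twist is diagonal with distinct eigenvalues, and the second is not diagonal.
\end{proof}

\begin{lem}\label{normal}
A normal subgroup $N$ of $P_m$ acts on $W_0$ either irreducibly or by scalars.
\end{lem}

\begin{proof}
We use Clifford's theorem \cite{Cl}. The restriction of $W_0$ to $N$ is semisimple, and $P_m$ permutes its isotypic components transitively. Each standard generator $\tau$ has a power that preserves every component. The operator $\tau$ is a polynomial in this power, because it is diagonalizable and the ratios of its eigenvalues are powers of $A$. So there is only one component.

Consequently $W_0=W_1\otimes W_2$, where $N$ acts irreducibly on $W_1$ and trivially on $W_2$, and each generator acts as $\tau_1\otimes\tau_2$. Both factors are diagonalizable. The exponents of $A$ in the eigenvalues of $\tau$ form, up to a shift, a subset of $\{0,8,24\}$ or of $\{3,15\}$. Such a set is not the sum of two sets that each have at least two elements. So one of $\tau_1,\tau_2$ is a scalar.

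Two generators that do not commute must be scalar on the same factor. By Lemma \ref{irred} all the generators are scalar on one factor, and by irreducibility this factor is one-dimensional.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonzero}]
For a band $j$ let $N_j\subset P_m$ be the kernel of deleting it. It contains a standard generator $\tau$. By Lemma \ref{irred} this generator is not a scalar, and hence neither is any of its nonzero powers.

Suppose that a normal subgroup $N$ acts irreducibly. If all the commutators $[\tau,h]$ with $h\in N$ were scalars, they would be roots of unity of order dividing $d=\dim W_0$. Then $\tau^d$ would commute with $N$, and so would be a scalar. Thus $N\cap N_j$ does not act by scalars, and by Lemma \ref{normal} it acts irreducibly.

By induction, the group $\bigcap_jN_j$ of Brunnian braids acts irreducibly on $W_0$, and $\dim W_0\geq2$. The span of the vectors $(B-1)\Pi u$ is a nonzero invariant subspace, so it is all of $W_0$. The functional $\varphi$ does not vanish on it.
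\end{proof}

\end{document}
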